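# Counting Voronoi cells and Delaunay polytopes of lattices in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of combinatorial types of Voronoi cells of $n$-dimensional lattices is $\exp(\frac12n^3\log n+O(n^3))$. The same holds for primitive parallelohedra and for L-types. The numbers of Delaunay polytopes and of perfect Delaunay polytopes are both $\exp(\Theta(n^2\log n))$. We also determine the growth of the largest volume of a Delaunay simplex and of the number of facets of the hypermetric cone. Finally, we show that testing hypermetricity is coNP-complete, and we solve Ziegler's problem on the facets of the cut polytope.

## 1. Results

A *Delaunay polytope* of a Euclidean lattice is a full-dimensional polytope whose vertices are the lattice points on an empty sphere. These polytopes form a tiling, dual to the tiling by Voronoi cells. An *L-type* is the Delaunay tiling of a positive definite form on $\mathbb Z^n$, up to $GL_n(\mathbb Z)$.

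If this tiling is a triangulation, the Voronoi cell is a *primitive parallelohedron*. Voronoi [Vo] proved that every primitive parallelohedron arises in this way, up to an affine map. Below, $c$ and $C$ denote positive absolute constants.

### Voronoi cells

Voronoi proved that there are finitely many L-types in each dimension. For $n\le5$ there are $1,2,5,52,110244$ types of Voronoi cells (see [DGSW]). Graphical zonotopes give $\exp(\Omega(n^2))$ types. To our knowledge, the order of growth of the logarithm was not known.

**Theorem 1.** *In dimension $n$, each of the following numbers is $\exp\big(\tfrac12n^3\log n+O(n^3)\big)$:*

1. *the number of combinatorial types of primitive parallelohedra;*
2. *the number of combinatorial types of Voronoi cells of lattices;*
3. *the number of L-types.*

### Delaunay polytopes

Let $D(n)$ be the number of affine types of $n$-dimensional Delaunay polytopes. Dutour [Du1] found $D(6)=6241$, after the earlier values $1,2,5,19,138$.

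A Delaunay polytope is *perfect* (or *extreme*) if the polynomials of degree at most 2 vanishing on its vertices form a one-dimensional space. Let $E(n)$ count the affine types of perfect ones. They are classified for $n\le7$ [Du3], and infinite series are known [ER, Du2, DR]. We know of no earlier superpolynomial lower bound for $E(n)$. For the homogeneous analogue, perfect forms, the growth $\exp(\Theta(n^2\log n))$ is due to van Woerden [vW] and Moshchevitin [Mo].

**Theorem 2.** $\ \tfrac12n^2\log n-O(n^2)\le\log E(n)\le\log D(n)\le2n^2\log n+O(n^2)$.

The *relative volume* of a simplex $\Delta$ in a lattice $L$ is $\operatorname{Vol}\Delta=n!\operatorname{vol}(\Delta)/\det L$. In 1937 Delone asked for its maximum $\operatorname{mv}(n)$ over Delaunay simplices. Santos, Schürmann and Vallentin [SSV] showed that $\limsup\log\operatorname{mv}(n)/(n\log n)$ lies in $[\frac12,1]$, the upper bound being Lovász's. They left open whether the limit exists. We show that it equals $\frac12$.

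**Theorem 3.** *Every simplex spanned by vertices of an $n$-dimensional Delaunay polytope has relative volume at most $(Cn)^{n/2}$. Moreover, $\operatorname{mv}(n)\ge(cn)^{n/2}$.*

### The hypermetric cone and the cut polytope

The classification in [Du1] uses the *hypermetric cone* $\mathrm{HYP}_n$. It consists of the vectors $(d_{ij})_{1\le i<j\le n}$ such that
$$H(b)d:=\sum_{i<j}b_ib_jd_{ij}\le0\qquad\text{for all }b\in\mathbb Z^n\text{ with }\sum b_i=1 .$$
The cone is full-dimensional, and finitely many of these inequalities suffice [DGL]. Avis and Grishukhin [AG] showed that membership is in coNP and that some restricted versions are hard. The complexity of membership itself was left open; see also [Av] and [DL, Ch. 28].

**Theorem 4.** *(a) $\mathrm{HYP}_n$ has $\exp\big(\frac12n^2\log n+O(n^2)\big)$ facets.*

*(b) Deciding whether $d\in\mathrm{HYP}_n$ is coNP-complete, even for integers $d_{ij}$ bounded by a polynomial in $n$.*

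Ziegler [Zi, §4.3] asked for a proof that the cut polytope of $K_n$, of dimension $d=\binom n2$, has more than $d^{cd}$ facets. Such bounds are known for other 0/1-polytopes [BP, CF].

**Theorem 5.** *The cut polytope of $K_n$ has at least $d^{(1/4-o(1))d}$ facets.*

We do not determine the optimal constants in Theorems 2 and 5.

## 2. Preliminaries

Let $X$ be a lattice or a translate of one. A *Delaunay function* on $X$ is a quadratic polynomial $f$ that is nonnegative on $X$ and has positive definite quadratic part $q$. Write $Z(f)$ for its zero set in $X$. For fixed $q$, the nonempty sets $Z(f)$ are exactly the vertex sets of the faces of the Delaunay tiling. We call them the *cells* of $q$.

We use three classical facts [Vo, DL]. A Delaunay polytope has at most $2^n$ vertices. A Voronoi cell has fewer than $2^{n+1}$ facets. The forms whose Delaunay tiling is a triangulation are dense.

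**Lemma 2.1.** *If $f$ is a Delaunay function, then every quadratic polynomial close enough to $f$ is positive on $X\setminus Z(f)$. In particular, an affinely independent cell of $q$ is a cell of all forms near $q$.*

*Proof.* On $X\setminus Z(f)$, the ratio $f(x)/(1+|x|^2)$ is bounded below by a positive number. For the second claim, correct the perturbed function by a small affine function so that it vanishes on $Z(f)$. ∎

**Lemma 2.2.** *Let $Q$ be a quadratic polynomial, and let $\|Q\|$ be the sum of the absolute values of its coefficients. If $N>2\|Q\|$, then $Q+N\sum x_i(x_i-1)$ has positive definite quadratic part and is positive on $\mathbb Z^n\setminus\{0,1\}^n$.*

*Proof.* The first claim is clear. For an integer point $x\notin\{0,1\}^n$, we have $\sum x_i(x_i-1)\ge\frac12\|x\|_\infty^2$ and $|Q(x)|\le\|Q\|\,\|x\|_\infty^2$. ∎

Write $\mu$ for the covering radius. For a primitive sublattice $L'\subset L$, identify $L/L'$ with the projection of $L$ orthogonal to $L'$.

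**Lemma 2.3.** *Let $0=L_0\subset\dots\subset L_m=L$ be primitive sublattices. Let $z$ lie in the Voronoi cell of $L$, and write $z=\sum z_j$ with $z_j$ in the span of $L_j/L_{j-1}$. Then for every $i$,*
$$\sum_{j\le i}|z_j|^2\le\sum_{j\le i}\mu(L_j/L_{j-1})^2 .$$

*Proof.* The origin is a point of $L_i$ closest to $z$, hence also to $z_1+\dots+z_i$. So the left side is at most $\mu(L_i)^2$. Rounding first in the quotient and then in $L_{i-1}$ gives $\mu(L_i)^2\le\mu(L_{i-1})^2+\mu(L_i/L_{i-1})^2$. ∎

If $v$ is a vertex of a Delaunay polytope with centre $o$, then $o-v$ lies in the Voronoi cell. Hence differences of vertices lie in twice the Voronoi cell.

## 3. Theorem 1: the upper bound

The three numbers in Theorem 1 are listed in nondecreasing order, so it suffices to bound the number of L-types. We encode each tiling by one integer matrix. The encoding is a periodic analogue of the secondary polytope [GKZ], and it uses an optimality property of Delaunay triangulations as in [Ra].

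**Coordinates.** Represent each L-type by a form $q$ for which the standard basis is LLL-reduced [LLL]. Thus the Gram–Schmidt vectors satisfy $q(\tilde b_j)\le2q(\tilde b_{j+1})$, and the Gram–Schmidt coefficients are at most $\frac12$ in absolute value.

By Lemma 2.3, a point of the Voronoi cell has Gram–Schmidt coordinates of absolute value at most $2^{n/2}$. Its ordinary coordinates therefore satisfy $|x_i|\le2^{n/2}+\frac12\sum_{j>i}|x_j|$, which gives $|x_i|\le3^n$. So differences of vertices of a Delaunay polytope have coordinates of absolute value at most $2\cdot3^n$.

**A linear functional.** Choose one Delaunay polytope of $q$ from each translation class, and triangulate each one using its own vertices. No compatibility between these triangulations is required. Let $\mathcal R(q)$ be the family of all sets $T$ of simplices obtained in this way. Each $T$ forms a fundamental domain for $\mathbb Z^n$, so $\sum_{\Delta\in T}\operatorname{Vol}\Delta=n!$.

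For a quadratic form $q'$, put
$$G_T(q')=\sum_{\Delta=[v_0,\dots,v_n]\in T}\operatorname{Vol}(\Delta)\sum_{i<j}q'(v_i-v_j).$$
This linear functional of $q'$ is given by a symmetric integer matrix with entries of absolute value at most $C^nn!$.

For positive definite $q'$, let $\widehat{q'}$ be the largest convex function that is at most $q'$ on $\mathbb Z^n$. Its maximal domains of linearity are the Delaunay polytopes of $q'$, and $\widehat{q'}-q'$ is periodic.

Let $q'_\Delta$ be the affine function that agrees with $q'$ at the vertices of $\Delta$. On $\Delta$ we have $q'_\Delta\ge\widehat{q'}$. In barycentric coordinates,
$$q'_\Delta-q'=\sum_{i<j}\lambda_i\lambda_j\,q'(v_i-v_j),\qquad\int_\Delta\lambda_i\lambda_j=\frac{\operatorname{Vol}\Delta}{(n+2)!}.$$
Therefore
$$G_T(q')\ \ge\ \Phi(q'):=(n+2)!\int_{[0,1]^n}(\widehat{q'}-q').\tag{1}$$
Equality holds if and only if $q'_\Delta=\widehat{q'}$ on every $\Delta\in T$. In particular, it holds for $T\in\mathcal R(q')$.

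**The code.** Choose $T_1,\dots,T_m\in\mathcal R(q)$, with $m\le\binom{n+1}2+1$, such that the $G_{T_i}$ affinely span $\{G_T:T\in\mathcal R(q)\}$. Call $(m,\sum_iG_{T_i})$ the *code* of $q$. The number of possible codes is at most
$$(C^nn!)^{\binom{n+1}2}=\exp\big(\tfrac12n^3\log n+O(n^3)\big).$$

It remains to show that the code determines the tiling. Suppose that $q'$ has the same code as $q$. Then $\sum_iG_{T_i}(q')=m\Phi(q')$, so (1) gives $G_{T_i}(q')=\Phi(q')$ for every $i$. By affine spanning, $G_T(q')=\Phi(q')$ for every $T\in\mathcal R(q)$.

Let $D$ be a Delaunay polytope of $q$. Lift its vertices by $q'$ and triangulate the upper hull. This gives a triangulation of $D$ on which the interpolant of $q'$ is concave. By the equality case of (1), that interpolant equals the convex function $\widehat{q'}$. So $\widehat{q'}$ is affine on $D$, and $D$ lies in a Delaunay polytope of $q'$. By symmetry, the two tilings coincide. ∎

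## 4. Theorem 1: the lower bound

We construct a form that lies on about $n^2/2$ families of walls between L-types, with roughly $n!$ walls in each family. We then show that the position of a nearby form can be chosen freely within each family. Throughout, $n$ is large.

### Step 1. Sets and permutations

Let $K=2^J$ satisfy $\log n\le K<2\log n$. Let $r$ be the largest multiple of 12 with $K(r+1)^2\le n$. Put
$$s=r^2,\qquad k=Ks=n-O(\sqrt{n\log n}),\qquad h=k/2 .$$
Divide $I=\{0,\dots,k-1\}$ into $K$ consecutive *blocks* of length $s$. For $4\le j\le J$, also divide $I$ into $2^j$ consecutive intervals of equal length, the *groups of level $j$*. Each group is a union of blocks.

Identify each block with an $r\times r$ grid. A *rectangle* is the product of any $3r/4$ rows and any $2r/3$ columns, so it has $s/2$ elements.

The indicator vectors of the rectangles span $\mathbb R^s$, since the indicators of the subsets of a fixed size between 1 and $r-1$ span $\mathbb R^r$. Choose rectangles $H_0,\dots,H_{s-2}$ whose indicators, together with the all-ones vector $\mathbf 1$, form a basis. For $1\le\alpha\le s-2$, define a rational linear form $\xi_\alpha$ on $\mathbb R^s$ by
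$$\xi_\alpha(\mathbf 1)=0,\qquad\xi_\alpha(1_{H_\beta})=\delta_{\alpha\beta}\quad(0\le\beta\le s-2).$$

An *index* is a tuple $\nu=(B,B',\alpha,\alpha')$, where $B<B'$ are blocks and $1\le\alpha,\alpha'\le s-2$. To each index attach:

- the set $S_\nu\subset I$ that equals $H_\alpha$ in $B$, $H_{\alpha'}$ in $B'$, and $H_0$ in every other block;
- the least level $j(\nu)\ge4$ at which $B$ and $B'$ lie in different groups;
- the set $\Pi_\nu$ of permutations of $I$ that preserve every group of level $j(\nu)$ and map $S_\nu$ onto the even numbers in $I$.

There are $\binom K2(s-2)^2=\frac12n^2(1-O(1/\log n))$ indices. For $j\ge4$, at most $k^22^{-j}$ of them have $j(\nu)>j$. Hence $\sum_\nu j(\nu)=O(n^2)$. For $j=j(\nu)$ we have
$$|\Pi_\nu|=\big((k/2^{j+1})!\big)^{2^{j+1}}\ge\big(k/(e\,2^{j+1})\big)^k .$$
Consequently
$$\sum_\nu\log|\Pi_\nu|\ge\tfrac12n^3\log n-O(n^3).\tag{2}$$

### Step 2. The base form

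Write $x=(y,t)\in\mathbb Z^I\times\mathbb Z^{n-k}$. Assign to each coordinate $t_l$ a vector $u_l\in\mathbb R^I$, as follows.

- For each row and each column of each block, one coordinate gets $2k$ times the indicator of that row or column.
- For each level $j$, one coordinate gets the vector with entries $\frac{h-1}2-m_j(i)$. Here $m_j(i)$ is the mean of the even numbers in the level-$j$ group containing $i$.
- The remaining coordinates get $0$.

There are enough coordinates, since $n-k\ge2rK+K$. Let $U_\nu$ consist of the coordinate of level $j(\nu)$ and the coordinates of all rows and columns disjoint from $S_\nu$.

For a permutation $\pi$ of $I$ and a set $U$ of $t$-coordinates, define
$$\phi_\pi(y)=\sum_i\pi(i)y_i-\sum_{i<i'}y_iy_{i'},$$
$$\psi_U(t)=\frac{|U|-1}2\sum_{l\in U}t_l+n\sum_{l\notin U}t_l-\sum_{l<l'}t_lt_{l'} .$$
We claim that the following hold on 0/1 vectors.

(i) $\phi_\pi\ge0$, and its zeros are the $k+1$ indicators of the sets $\{i:\pi(i)<a\}$, $0\le a\le k$.

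(ii) $\psi_U\ge0$, and its zeros are $0$ and $1_U$.

(iii) For $\pi\in\Pi_\nu$, we have $\phi_\pi(y)+\sum_{l\in U_\nu}\langle u_l,y\rangle\ge0$, and its zeros are $0$ and $1_{S_\nu}$.

Claim (i) holds because $a$ distinct nonnegative integers have sum at least $\binom a2$, with equality only for $0,\dots,a-1$.

For (ii), deleting an element outside $U$ from the support of $t$ strictly lowers the value. On an $a$-subset of $U$, the value is $a(|U|-a)/2$.

For (iii), the linear coefficient of $y_i$ is at least $k$ when $i\notin S_\nu$. So deleting such an $i$ strictly lowers the value. For $i\in S_\nu$ the coefficient is $\frac{h-1}2+\eta_i$, where $\eta_i=\pi(i)-m_{j(\nu)}(i)$. These numbers satisfy $\sum_{i\in S_\nu}\eta_i=0$ and $|\eta_i|\le k/16=h/8$. On an $a$-subset of $S_\nu$, the value is therefore at least
$$\frac{a(h-a)}2-\frac h8\min(a,h-a)\ \ge\ \frac h8\min(a,h-a),$$
and it is zero for $a=0$ and $a=h$. This proves (iii).

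Now put
$$F_{\pi,U}(x)=\phi_\pi(y)+\sum_lt_l\langle u_l,y\rangle+M\psi_U(t)+N\sum_ix_i(x_i-1),$$
where the last sum runs over all $n$ coordinates. The quadratic part $q_0$ of this polynomial does not depend on $\pi$ or $U$.

Let $C_\pi$ be the set of points $(y,0)$ with $y$ as in (i). Put $a_\nu=(0,1_{U_\nu})$ and $b_\nu=(1_{S_\nu},1_{U_\nu})$. Choose $M$ large, and then $N$ large. By (i)–(iii) and Lemma 2.2, we obtain Delaunay functions on $\mathbb Z^n$ with
$$Z(F_{\pi,\emptyset})=C_\pi\quad\text{for every }\pi,$$
$$Z(F_{\pi,U_\nu})=C_\pi\cup\{a_\nu,b_\nu\}\quad\text{for }\pi\in\Pi_\nu .$$
The set $\Delta_{\nu,\pi}=C_\pi\cup\{a_\nu\}$ is affinely independent, and its affine hull contains $b_\nu$.

### Step 3. Perturbing the form

For $W(y)=\sum_{i<i'}w_{ii'}y_iy_{i'}$, with the convention $w_{i'i}=w_{ii'}$, and for $\pi\in\Pi_\nu$, put
$$\Lambda_{\nu,\pi}(W)=\sum_{\substack{i\in S_\nu,\ i'\notin S_\nu\\ \pi(i')<\pi(i)}}w_{ii'} .$$

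**Lemma 4.1.** *Suppose that all $\Lambda_{\nu,\pi}(W)$ are nonzero. Then there is a positive definite form $q$ whose Delaunay tiling is a triangulation, for which every $C_\pi$ is a cell, and for which*
$$\Delta_{\nu,\pi}\text{ is a cell}\iff\Lambda_{\nu,\pi}(W)<0 .$$

*Proof.* The linear function $\lambda_\pi(y)=\sum_iy_i\sum_{\pi(i')<\pi(i)}w_{ii'}$ agrees with $W$ on $C_\pi$. Consider
$$f=F_{\pi,U_\nu}+\varepsilon(W-\lambda_\pi).$$
It has quadratic part $q_0+\varepsilon W$, it vanishes on $\Delta_{\nu,\pi}$, and $f(b_\nu)=-\varepsilon\Lambda_{\nu,\pi}(W)$. For small $\varepsilon>0$ it is positive at all other lattice points, by Lemma 2.1.

Choose $q$ very close to $q_0+\varepsilon W$ such that its Delaunay tiling is a triangulation. For each pair $(\nu,\pi)$ there is a polynomial close to $f$, with quadratic part $q$, that vanishes on $\Delta_{\nu,\pi}$. It has the same sign as $f$ at every other lattice point.

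All polynomials with quadratic part $q$ that vanish on $\Delta_{\nu,\pi}$ take the same value at $b_\nu$, because $b_\nu$ lies in the affine hull. This proves the equivalence. The sets $C_\pi$ remain cells by Lemma 2.1. ∎

**Lemma 4.2.** *The numbers $\Lambda_{\nu,\pi}(W)$ realize at least $\prod_\nu|\Pi_\nu|$ sign patterns without zeros.*

*Proof.* For $\nu=(B,B',\alpha,\alpha')$, let $W_\nu(y)=-\xi_\alpha(y|_B)\,\xi_{\alpha'}(y|_{B'})$.

Let $\kappa$ be an index with $j(\kappa)\ge j(\nu)$, and let $\pi\in\Pi_\kappa$. Then $B$ and $B'$ lie in different groups of level $j(\kappa)$, so $\pi$ places all of $B$ before all of $B'$. Hence
$$\Lambda_{\kappa,\pi}(W_\nu)=-\xi_\alpha(1_{B\setminus S_\kappa})\,\xi_{\alpha'}(1_{B'\cap S_\kappa})=\xi_\alpha(1_{B\cap S_\kappa})\,\xi_{\alpha'}(1_{B'\cap S_\kappa})=\delta_{\kappa\nu}.\tag{3}$$

For fixed $\kappa$, the linear forms $\Lambda_{\kappa,\pi}$ are pairwise distinct. Indeed, $\Lambda_{\kappa,\pi}$ records the relative order of every $i\in S_\kappa$ and $i'\notin S_\kappa$. This determines $\pi$, because $S_\kappa$ and its complement alternate in the order $\pi$.

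Fix $W^*$ whose coefficients, together with 1, are linearly independent over $\mathbb Q$. Consider $W=W^*+\sum z_\nu W_\nu$ with all $z_\nu\in\mathbb Q$. By (3),
$$\Lambda_{\kappa,\pi}(W)=z_\kappa+\theta_{\kappa,\pi},\qquad\theta_{\kappa,\pi}=\Lambda_{\kappa,\pi}\Big(W^*+\sum_{j(\nu)>j(\kappa)}z_\nu W_\nu\Big).$$
For fixed $\kappa$, the numbers $\theta_{\kappa,\pi}$ are distinct, since their differences are irrational.

Choose the $z_\kappa$ one at a time, in order of nonincreasing level. When $z_\kappa$ is chosen, the $\theta_{\kappa,\pi}$ are already fixed. So there are $|\Pi_\kappa|+1$ possibilities for the signs belonging to $\kappa$, and later choices do not change them. ∎

### Step 4. Passing to combinatorial types

For each pattern from Lemma 4.2, take a form $q$ from Lemma 4.1. Its Voronoi cell $P$ is a primitive parallelohedron. We show that each combinatorial type of $P$ accounts for at most $\exp(O(n^3))$ patterns. Together with (2), this proves Theorem 1.

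Write $P_v=P\cap(P+v)$. This is a facet exactly when $\{0,v\}$ is a cell. Since the Delaunay tiling is a triangulation, facets $P_{v_1},\dots,P_{v_m}$ meet exactly when $\{0,v_1,\dots,v_m\}$ is a cell.

In the abstract face lattice of $P$, record:

- for each $i\in I$, the facets $P_{-e_i}$ and $P_{e_i}$, and the isomorphism between their face lattices induced by translation by $e_i$;
- for each index $\nu$, the facet $P_{a_\nu}$, or the fact that there is no such facet.

An isomorphism of face lattices is determined by the image of one complete flag. The polytope $P$ has at most $2^{n(n+1)}$ flags, since a flag is determined by a sequence of $n$ facets. So there are at most $\exp(O(n^3))$ records for each combinatorial type.

The record identifies the facet $P_{(1_T,0)}$ for every nonempty $T\subset I$, by induction on $|T|$. Singletons are recorded. Let $v=(1_T,0)$ and $i\notin T$. The set $\{0,e_i,v+e_i\}$ lies in some $C_\pi$, so $P_{e_i}\cap P_{v+e_i}$ is a ridge. This ridge is the translate by $e_i$ of the known face $P_{-e_i}\cap P_v$. It lies in exactly two facets, which identifies $P_{v+e_i}$.

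The record therefore tells us which sets $\Delta_{\nu,\pi}$ are cells. By Lemma 4.1, it determines the sign pattern. ∎

## 5. The upper bounds in Theorems 3 and 2

A lattice is *stable* if it has determinant 1 and all its sublattices have determinant at least 1. We use two published results.

**(A)** Every lattice has a chain of primitive sublattices $0=L_0\subset\dots\subset L_m=L$ such that $L_j/L_{j-1}$ is $\delta_j$ times a stable lattice, with $\delta_1<\dots<\delta_m$. This is the canonical filtration of Stuhler and Grayson; see [RS, §2].

**(B)** A stable lattice of rank $n$ has covering radius at most $C\sqrt n$. Regev and Stephens-Davidowitz [RS, §6] derived this from the slicing conjecture, which Klartag and Lehec [KL] proved.

**Upper bound in Theorem 3.** Take the chain in (A), and let $n_j$ be the rank of $L_j/L_{j-1}$. For $z=\sum z_j$ in the Voronoi cell, Lemma 2.3 and (B) give
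$$\sum_{j\le i}\big(|z_j|^2-C^2n_j\delta_j^2\big)\le0\qquad\text{for every }i .$$
The weights $\delta_j^{-2}$ decrease, so summation by parts yields $\sum_j|z_j|^2/\delta_j^2\le C^2n$.

Since $\det L=\prod\delta_j^{n_j}$, the linear map $z\mapsto\sum z_j/\delta_j$ takes $L$ to a lattice of determinant 1. It takes every difference of vertices of a Delaunay polytope to a vector of length at most $2C\sqrt n$. Hadamard's inequality now bounds the relative volume by $(2C\sqrt n)^n$. ∎

**Upper bound in Theorem 2.** Let $D$ be a Delaunay polytope of $L$. Choose affine coordinates in which a simplex of largest volume spanned by vertices of $D$ is $[0,e_1,\dots,e_n]$. By maximality, $D\subset[-1,1]^n$.

Now $L$ contains $\mathbb Z^n$ with index $V\le(Cn)^{n/2}$. The number $a_n(V)$ of such lattices is at most $V^n$, by the standard recursion $a_n(V)=\sum_{d\mid V}d^{n-1}a_{n-1}(V/d)$.

Put $\bar v=(1,v)$ and $m=\binom{n+2}2$. Choose at most $m$ vertices $v_i$ such that the matrices $\bar v_i\bar v_i^{T}$ span the corresponding matrices of all vertices. Let $G=\sum\bar v_i\bar v_i^{T}$.

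The pair $(L,G)$ determines $D$. Indeed, suppose that $D'$, with Delaunay function $f'$, gives the same pair. The value $f'(v)$ is a linear function of $\bar v\bar v^T$, so $\sum f'(v_i)=0$. Hence $f'$ vanishes at every $v_i$, and then at all vertices of $D$. So $D\subset D'$, and symmetry gives $D=D'$.

Let $A$ be a basis matrix of $\mathbb Z\oplus L$. Then $G$ lies in $A\operatorname{Sym}_{n+1}(\mathbb Z)A^T$, which contains $\operatorname{Sym}_{n+1}(\mathbb Z)$ with index $V^{n+2}$. The entries of $G$ are at most $m$ in absolute value. Therefore
$$D(n)\le\sum_{V\le(Cn)^{n/2}}V^{2n+2}(2m+1)^m\le\exp\big(2n^2\log n+O(n^2)\big).\qquad∎$$

## 6. The lower bounds in Theorems 3 and 2

Let $k$ be large, and write $\sigma(x)=\sum x_i$. The next lemma is the averaging argument that Moshchevitin [Mo] used for perfect forms.

**Lemma 6.1.** *There is an odd prime $p$ with $\log p=\frac12k\log k+O(k)$ for which at least $p^{k-1}/2$ lattices $L\supset\mathbb Z^k$ satisfy*
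$$[L:\mathbb Z^k]=p,\qquad\sigma(L)=p^{-1}\mathbb Z,\qquad|x|>2\ \text{ for all }x\in L\setminus\mathbb Z^k .$$

We call these lattices *good*.

*Proof.* Let $\omega$ be the volume of the ball of radius 3 in $\mathbb R^k$. Take a prime $p$ between $1/(4\omega)$ and $1/(2\omega)$.

Consider the $p^{k-1}$ lattices $\mathbb Z^k+\mathbb Z\,a/p$, where $a\in\mathbb F_p^k$ and $\sum a_i=1$. Any two of them intersect in $\mathbb Z^k$. By comparing volumes, the ball of radius 2 contains at most $p^k\omega\le p^{k-1}/2$ points of $p^{-1}\mathbb Z^k$. Each nonintegral one excludes at most one lattice. ∎

The polynomial
$$f_\triangle(x)=\sum x_i(x_i-1)+\sigma(\sigma-1)=|x|^2-1+(\sigma-1)^2\tag{4}$$
is a Delaunay function on every good lattice, with zero set $\{0,e_1,\dots,e_k\}$. This simplex has relative volume $p$, which completes the proof of Theorem 3.

We next join two cells in adjacent layers, in the spirit of [Du2, DR].

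**Lemma 6.2.** *Let $f_0,f_1$ be Delaunay functions on $X\subset\mathbb R^k$ with the same quadratic part. Put*
$$F_M(x,t)=(1-t)f_0(x)+tf_1(x)+Mt(t-1).$$

*(a) For large $M$, $F_M$ is a Delaunay function on $X\times\mathbb Z$, and all its zeros have $t\in\{0,1\}$.*

*(b) If $\min_{\mathbb R^k}f_0\ne\min_{\mathbb R^k}f_1$, then some $F_M$ is a Delaunay function on $X\times\mathbb Z$ that has a zero with $t\notin\{0,1\}$.*

*Proof.* The polynomial $F_M$ is quadratic, because $f_1-f_0$ is affine. Completing the square gives
$$\rho_M(t):=\min_{x\in\mathbb R^k}F_M(x,t)=\rho_0(t)+Mt(t-1),$$
a polynomial of degree at most 2. The quadratic part of $F_M$ is positive definite exactly when the coefficient of $t^2$ in $\rho_M$ is positive. For large $M$ this holds, and $\rho_M(t)>0$ for all integers $t\ne0,1$. This proves (a).

For (b), take the least $M$ such that $F_M\ge0$ on $X\times\mathbb Z$. It exists, since the set of such $M$ is closed, nonempty and bounded below. For every integer $t$ we have $\rho_M(t)\ge-\mu^2$, where $\mu$ is the covering radius of $X$ for the common quadratic part. Also $\rho_M(0)\ne\rho_M(1)$.

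So $\rho_M$ is nonconstant and bounded below on $\mathbb Z$, and its $t^2$-coefficient is positive. Thus $F_M$ is a Delaunay function. If all its zeros had $t\in\{0,1\}$, Lemma 2.1 would allow us to decrease $M$. ∎

**Lower bound in Theorem 2.** Let $L$ be good, and put $X=\{x\in L:p\,\sigma(x)\text{ is odd}\}$. This is a translate of a lattice. Its integral points are the integer vectors with odd coordinate sum. For $\beta\ge1$, define
$$f_0=|x|^2-1+\beta(\sigma^2-1),\qquad f_1=|x|^2-\sigma+\beta(\sigma-1)(\sigma-3).$$
Both are nonnegative on $X\cap\mathbb Z^k$. On that set, the zeros of $f_0$ are the vectors $\pm e_i$, and the zeros of $f_1$ are the 0/1 vectors of weight 1 or 3.

*Choice of $\beta$.* For $\beta=1$, both functions are at least $|x|^2-\frac{13}4$, so both are Delaunay functions on $X$. For large $\beta$, $f_0$ is negative at a fixed point of $X$ with $\sigma=1/p$. Fix the largest $\beta$ for which both functions are nonnegative on $X$.

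By Lemma 2.1, for some $\iota\in\{0,1\}$ the function $f_\iota$ has a zero $z\in X$ with $\partial f_\iota(z)/\partial\beta<0$. Otherwise $\beta$ could be increased. Then $\sigma(z)$ is not an odd integer, so $z\notin\mathbb Z^k$. As $p$ is prime,
$$L=\mathbb Z^k+\mathbb Zz.\tag{5}$$

*Rigidity.* Let $g_0,g_1$ be polynomials of degree at most 2, with the same quadratic part, that vanish on $Z(f_0)$ and $Z(f_1)$ respectively. We claim that $(g_0,g_1)$ is a multiple of $(f_0,f_1)$.

Since $g_0(\pm e_i)=0$, the quadratic part has the form $\gamma|x|^2+\sum_{i<j}c_{ij}x_ix_j$. The function
$$g_1-\gamma(|x|^2-\sigma)-\sum_{i<j}c_{ij}x_ix_j$$
is affine and vanishes at every $e_i$, so it is a multiple of $\sigma-1$. Evaluating at vectors of weight 3 shows that $c_{ij}+c_{il}+c_{jl}$ is the same for all triples.

Comparing the triples $ijl,ijm$ with $ilm,jlm$ gives $c_{ij}=c_{lm}$ for disjoint pairs. Since $k\ge5$, all $c_{ij}$ are equal. So the quadratic part is $\alpha|x|^2+\alpha'\sigma^2$ for some $\alpha,\alpha'$.

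The integral zeros of each $f_i$ affinely span $\mathbb R^k$, so
$$g_0=\alpha(|x|^2-1)+\alpha'(\sigma^2-1),\qquad g_1=\alpha(|x|^2-\sigma)+\alpha'(\sigma-1)(\sigma-3).$$
Evaluating $g_\iota$ at $z$ gives $\alpha'=\alpha\beta$. This proves the claim.

*The perfect polytope.* On $\mathbb R^k$ we have
$$\min f_1\le f_1(2\cdot\mathbf 1/k)=4/k-2-\beta<-1-\beta=\min f_0 .$$
Take $F=F_M$ from Lemma 6.2(b). Then $\operatorname{conv}Z(F)$ is a Delaunay polytope of dimension $k+1$.

Let $g$ have degree at most 2 and vanish on $Z(F)$. By the claim, $g-\alpha F$ vanishes on the hyperplanes $t=0$ and $t=1$ for some $\alpha$. So it is a multiple of $t(t-1)$. The additional zero of $F$ forces $g=\alpha F$. Hence the polytope is perfect.

*Counting.* Mark the $k+3$ vertices
$$(e_1,0),\dots,(e_k,0),\ (-e_1,0),\ (e_1,1),\ (z,\iota).$$
The first $k+2$ form an affine frame. So the marked affine type determines $z$, and hence $L$ by (5). Each affine type has at most $2^{(k+1)(k+3)}$ markings. Therefore
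$$E(k+1)\ge p^{k-1}\,2^{-(k+1)(k+3)-1}=\exp\big(\tfrac12k^2\log k-O(k^2)\big).\qquad∎$$

## 7. The hypermetric cone: proof of Theorem 4

We use a standard identity [DL]. Suppose that a quadratic polynomial $F$, with quadratic part $q$, vanishes at points $x_i$. Put $d_{ij}=q(x_i-x_j)$. Then
$$H(b)d=-F\Big(\sum b_ix_i\Big)\qquad\text{whenever }\sum b_i=1.\tag{6}$$

**Part (a), upper bound.** Let $n\ge2$, and use the points $0,e_1,\dots,e_n$. By (6), $\mathrm{HYP}_{n+1}$ is linearly isomorphic to the cone of forms $q$ such that $q(x)-\sum q(e_i)x_i\ge0$ on $\mathbb Z^n$. These forms are positive semidefinite.

Take $q$ in the relative interior of the facet defined by $b=(b_0,\dots,b_n)$. If $q$ were singular, all forms in the facet would vanish on its kernel. The facet would then have dimension at most $\binom n2<\binom{n+1}2-1$. So $q$ is positive definite.

By (6), the points $0,e_1,\dots,e_n$ and $(b_1,\dots,b_n)$ are vertices of one Delaunay polytope. Replacing $e_i$ by the last point gives a simplex of relative volume $|b_i|$. Theorem 3 gives $|b_i|\le(Cn)^{n/2}$, and the upper bound follows.

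**Part (a), lower bound.** Let $L$ be good, and let $f_0=f_\triangle$ be the function (4). The edge graph of the corresponding Delaunay tiling of $L$ is connected, so there is a cell $\{0,v\}$ with $v\notin\mathbb Z^k$. Lemma 6.2(a) gives a Delaunay function on $L\times\mathbb Z$ whose zeros are exactly
$$(0,0),\ (e_1,0),\dots,(e_k,0),\ (0,1),\ (v,1).$$
Their integer affine dependencies are the multiples of one vector $w\in\mathbb Z^{k+3}$. It has at least two nonzero entries in each layer. Any nonzero multiple of $w$ determines $v$, and hence $L$.

By (6), these points give a vector $d\in\mathrm{HYP}_{k+3}$. The inequalities tight at $d$ are exactly those with $b=e_i+mw$, $m\in\mathbb Z$. For $m=0$ we have $H(b)=0$. For $m\ne0$, the vector $b$ has at least three nonzero entries, so $H(b)\ne0$.

Thus $d$ lies on the boundary of the cone, and some $b=e_i+mw$ with $m\ne0$ defines a facet. This facet determines the products $b_jb_l$, $j\ne l$, up to a common factor. Since $b$ has at least three nonzero entries and sum 1, the facet determines $b$. Together with $i$, it then determines $L$.

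So $\mathrm{HYP}_{k+3}$ has at least $p^{k-1}/(2(k+3))$ facets, as required.

**Part (b).** By the coefficient bound above, a violated facet inequality is a certificate of polynomial size. So the problem is in coNP.

It is coNP-hard to decide whether a given stable set $S$ in a graph $\Gamma$ has maximum size. Indeed, to test whether a graph has stability number at most $r$, join it completely to a stable set $S$ of $r$ new vertices.

Let $\Gamma$ have vertices $1,\dots,m$. Put
$$Q(x,t)=\sum_{ij\in E(\Gamma)}x_ix_j+t\Big(|S|-\sum_ix_i\Big).$$
On 0/1 vectors with $t=0$, we have $Q\ge0$. On those with $t=1$, the minimum of $Q$ is $|S|-\alpha(\Gamma)$, where $\alpha(\Gamma)$ is the stability number. This holds because deleting an endpoint of an edge inside the support of $x$ never increases $Q$.

Let $F$ be the polynomial obtained from $Q$ by Lemma 2.2, with $N=2\|Q\|+1$. Then $F\ge0$ on $\mathbb Z^{m+1}$ if and only if $S$ has maximum size.

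The polynomial $F$ vanishes at $(0,0),(e_1,0),\dots,(e_m,0),(1_S,1)$. These points form an affine basis of $\mathbb Z^{m+1}$. By (6), the corresponding vector $d$ is hypermetric if and only if $S$ has maximum size. Its entries are polynomially bounded integers and are computable in polynomial time. ∎

In particular, the separation problem for hypermetric inequalities is strongly NP-hard.

## 8. The cut polytope: proof of Theorem 5

Fix one node on side 0 of every cut. Then the affine functions on the cut polytope of $K_{k+1}$ are exactly the functions of degree at most 2 on $\{0,1\}^k$. We first give a Boolean version of the layering construction.

**Lemma 8.1.** *Let $f\ge0$ on $\{0,1\}^k$ define a facet of the cut polytope of $K_{k+1}$. Suppose that its convex envelope on $[0,1]^k$ has $A$ maximal domains of linearity. Then the cut polytope of $K_{k+m+1}$ has at least $A^m$ facets.*

*Proof.* There are $A$ affine functions $\ell\le f$ that agree with $f$ on an affinely spanning subset of $\{0,1\}^k$.

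In variables $(y,t)\in\{0,1\}^{k+m}$, the equations $t_it_j=0$ for $i\ne j$ define a face of the larger cut polytope. Its vertices have $t\in\{0,e_1,\dots,e_m\}$. Every affine function on this face has the form $g(y)-\sum t_i\lambda_i(y)$, with $g$ of degree at most 2 and each $\lambda_i$ affine.

Choose any $\ell_1,\dots,\ell_m$ among the $A$ functions above. Then $f(y)-\sum t_i\ell_i(y)$ is nonnegative on the face. Suppose that $g-\sum t_i\lambda_i$ vanishes at all its zeros. Taking $t=0$ gives $g=\alpha f$ for some $\alpha$. Taking $t=e_i$ then gives $\lambda_i=\alpha\ell_i$.

So each choice defines a facet of the face, and different choices give different facets. A polytope has at least as many facets as any of its faces. ∎

We apply the lemma to a clique-web inequality [DL, Ch. 29]. Let $a-b=2r+1$ with $b\ge2$. Put $\epsilon_i=1$ for $i\le a$ and $\epsilon_i=-1$ for $a<i\le a+b$. Let $\mathcal W$ be the set of pairs in $\{1,\dots,a\}$ at cyclic distance at most $r$. Deza and Laurent proved that
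$$\sum_{i<j}\epsilon_i\epsilon_jx_{ij}-\sum_{ij\in\mathcal W}x_{ij}\le0$$
defines a facet of the cut polytope of $K_{a+b}$.

Take $b=2h$, so that $k=a+b-1=2r+4h$. Fix the last node on side 0. Let $f$ be minus the left side, with $x_{ij}=|y_i-y_j|$.

Restrict $f$ to the face of the cube where $y_i=0$ for $i>2r$. This can only decrease the number of domains of linearity of the envelope. Let $\Gamma$ be the graph on $\{1,\dots,2r\}$ whose edges are the pairs with $r<j-i\le r+2h$. Every edge has $i\le r<j$. After replacing $y_j$ by $1-y_j$ for $r<j\le2r$, the restriction of $f$ is
$$\sum_{ij\in E(\Gamma)}|y_i-y_j|+\text{an affine function}.$$

This expression is convex on the solid cube, and it is affine on each simplex given by an ordering of the coordinates. So it is the convex envelope of its values at the vertices. Its maximal domains of linearity correspond to the acyclic orientations of $\Gamma$.

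For $0\le l\le\lfloor r/h\rfloor-2$, the intervals $(lh,(l+1)h]$ and $(r+(l+1)h,\,r+(l+2)h]$ span a copy of $K_{h,h}$ in $\Gamma$. These copies are disjoint. Alternating orders give $(h!)^2$ acyclic orientations of each, and every combination extends to an acyclic orientation of $\Gamma$. Hence
$$A\ge(h!)^{2(\lfloor r/h\rfloor-1)} .$$

Finally, choose $r=\lfloor n/4\rfloor$, $h=\lfloor n/\log n\rfloor$ and $m=n-k-1$. Then
$$m\log A\ge\big(\tfrac14-o(1)\big)n^2\log n=\big(\tfrac14-o(1)\big)d\log d.\qquad∎$$
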